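# Diffusivity at arbitrary disorder for random walks in one-parameter i.i.d. environments, $d\ge3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a uniformly elliptic i.i.d. environment on $\mathbb Z^d$, $d\ge3$, whose transition vectors lie on a line. This includes every elliptic two-valued environment. We prove a quenched invariance principle with nondegenerate covariance, including when the velocity is zero. No smallness, symmetry or ballisticity is assumed. For two-valued environments with distinct drifts, we also prove that the velocity is continuous and strictly monotone in the density.

## 1. Results

Let $(\omega_x)_{x\in\mathbb Z^d}$ be i.i.d. probability vectors on $\{\pm e_1,\dots,\pm e_d\}$, with entries bounded below by a positive constant. Under the quenched law $P^\omega_y$, the walk $X$ starts at $y$ and jumps from $x$ to $x+e$ with probability $\omega_x(e)$. The symbols $\mathbb P,\mathbb E$ average over all randomness, with $X_0=0$ unless stated otherwise.

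**Theorem 1.** *Let $d\ge3$, and suppose that the law of $\omega_0$ is supported on an affine line. There are a deterministic vector $v$ and a deterministic positive definite matrix $\Sigma$ such that, for almost every $\omega$, the process $n^{-1/2}(X_{\lfloor nt\rfloor}-ntv)_{t\ge0}$ converges in law under $P^\omega_0$ to Brownian motion with covariance $\Sigma$.*

**Theorem 2.** *Let $d\ge3$, and let $q_0,q_1$ be probability vectors with positive entries and means $\bar q_0\ne\bar q_1$. Let $\omega_0=q_1$ with probability $p$ and $\omega_0=q_0$ otherwise. Then $v(p)=\bar q_0+\vartheta(p)(\bar q_1-\bar q_0)$, where $\vartheta$ is continuous and strictly increasing on $(0,1)$. In particular, the walk is ballistic for all but at most one $p\in(0,1)$.*

For example, let $\omega_x(\pm e_1)=(1\pm\xi_x)/2d$ and let all other entries be $1/2d$, where the $\xi_x$ are i.i.d. and $\|\xi_0\|_\infty<1$. If $\xi_0$ is symmetric, then $v=0$. In $d=1$ this is Sinai's walk, which moves on the scale $\log^2n$. By Theorem 1 it is diffusive in every $d\ge3$, however strong the drift. If $\xi_0=\pm a\ne0$ with probabilities $p$ and $1-p$, the walk is ballistic exactly when $p\ne1/2$.

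**Previous results.** Diffusivity of zero-speed walks in i.i.d. environments in $d\ge3$ is a long-standing problem. To my knowledge, it was known only in three settings.

- *Special structure:* reversible, balanced [L] or doubly stochastic [KT] environments.
- *Small isotropic disorder:* Bricmont and Kupiainen [BK], and Sznitman and Zeitouni [SZ] for diffusions. Baur and Bolthausen [BB] obtain exit laws for certain small anisotropic perturbations.
- *High dimension:* Bolthausen, Sznitman and Zeitouni [BSZ] allow strong disorder when at least seven coordinates perform simple random walk, or thirteen without a symmetry assumption. For the symmetric example above this requires $d\ge8$.

For nonzero speed, invariance principles were known under ballisticity conditions [Sz, BDR, BZ, RS].

For two-valued environments, Holmes and Salisbury proved weak monotonicity of the velocity [HS1]. They recently proved that it is deterministic for every law supported on a line, without ellipticity [HS2]. They also report announcements by OpenAI of the law of large numbers for general elliptic environments, and of ballisticity under uniform ellipticity and directional transience. These statements do not address fluctuations at zero speed or strict monotonicity, and we do not use them. We do not treat $d=2$, non-elliptic environments or general i.i.d. laws.

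**Method.** Bethuelsen and Heydenreich [BH] drive a walk by two stacks of steps, a coupling that also appears in [HS1]. The number of steps taken from one stack is then monotone, so they can dominate the walk by one restarted in a fully occupied environment. We instead dominate the walk, from both sides, by walks restarted after a random sequence of forced steps. The restarted walks are unlikely to visit any given site. A decision-tree inequality then shows that their quenched laws are nearly deterministic.

## 2. The two-stack coupling

After slightly extending the segment that supports the law, we can write
$$\omega_x=\alpha_xr_1+(1-\alpha_x)r_0,\qquad \alpha_x\in[\kappa,1-\kappa],$$
where $\kappa>0$ and $r_0,r_1$ have positive entries. Let $u_i$ be the mean of $r_i$, and put $w=u_1-u_0$. We assume $w\ne0$. The case $w=0$ is handled at the end of Section 4.

Write $\alpha_x=\varphi(U_x)$, with $\varphi$ nondecreasing and the $U_x$ i.i.d. uniform on $[0,1]$. We identify $\omega$ with $U$.

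We *mark* the walk as follows. At $x$ it chooses type 1 with probability $\alpha_x$ and type 0 otherwise, and then jumps according to the corresponding $r_i$. Let $N_j$ count the type 1 steps among the first $j$, and put $h_j(y)=E^\omega_yN_j$. Then $X_j-ju_0-N_jw$ is a martingale with bounded increments.

Fix $\ell\in\mathbb R^d$ with $\ell\cdot w=1$, and put $Y_j=\ell\cdot(X_j-X_0)$. Let $\tau_t$ be an independent geometric time on $\{1,2,\dots\}$ with mean $t\ge2$. Constants $c,C$ may depend on the model and on $\ell$.

Take two independent i.i.d. *stacks* of steps, with laws $r_1$ and $r_0$. Let $\Gamma(i,j)$ be the sum of the first $i$ entries of stack 1 and the first $j$ entries of stack 0. Take independent uniform variables $V_z$, $z\in\mathbb Z_+^2$. Draw an arrow from $z$ to $z+(1,0)$ if $V_z\le\alpha_{\Gamma(z)}$, and to $z+(0,1)$ otherwise. This planar picture is also used in [HS2]. For points on the same antidiagonal, write $z\preceq z'$ if their first coordinates are in this order. The coupling has two properties.

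**(S1)** Suppose that an up-right path chooses each direction using only the entries it has already consumed and randomness independent of the stacks. At any fixed time, the unused entries form fresh independent stacks. In particular, $\Gamma$ maps the arrow path from a fixed $z$ to a marked walk in $\omega$ started at $\Gamma(z)$.

**(S2)** Arrow paths from $z\preceq z'$ remain ordered, since they cannot cross without meeting. For the same reason, increasing $U$ or decreasing $V$ moves every path upwards in the order $\preceq$. In particular, $h_j(y)$ is nondecreasing in $U$.

**Lemma 3.** *Let $n\ge1$.*

(a) *For $y\in\mathbb Z^d$, we have $\sum_{i=0}^n\mathbb P(\Gamma(i,n-i)=y)\le Cn^{-(d-1)/2}$.*

(b) *For $y\in\mathbb R$ and $x\ge0$, the probability that some $z\preceq z'$ on the $n$th antidiagonal satisfy $\ell\cdot\Gamma(z)>y+x$ and $\ell\cdot\Gamma(z')\le y$ is at most $Ce^{-cx}$.*

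*Proof.* Split the $n$ summands of $\Gamma(i,n-i)$ into two halves. By the standard local limit bound, each half takes any given value with probability at most $Cn^{-d/2}$. If the total is $y$, one half deviates from its mean by at least $|y-nu_0-iw|/2$. Chebyshev's inequality gives
$$\mathbb P(\Gamma(i,n-i)=y)\le Cn^{-d/2}\min\{1,\,n|y-nu_0-iw|^{-2}\}.$$
Summing over $i$ proves (a). The same argument in one dimension gives
$$\sum_i\mathbb P\big(\ell\cdot\Gamma(i,n-i)\in[y,y+1]\big)\le C.\tag{1}$$

On the event in (b), there are $i$ and $k\ge1$ such that $\ell\cdot\Gamma(i,n-i)\in(y+x,y+x+C]$ and
$$D:=\ell\cdot\big(\Gamma(i+k,n-i-k)-\Gamma(i,n-i)\big)<-x.$$
Then $\ell\cdot\Gamma(i,n-i-k)$ lies within $Ck$ of $y+x$. This variable is independent of $D$, which is a sum of $k$ bounded independent variables of mean 1. By (1) and Hoeffding's inequality, the probability is at most $\sum_kCke^{-c(k+x)}$. ∎

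Given an integer $m\ge1$, let $\iota$ be independent and uniform on $\{0,\dots,\lfloor\kappa m/2\rfloor\}$. Let $\mu_+$ be the law of $\Gamma(m-\iota,\iota)$ and $\mu_-$ the law of $\Gamma(\iota,m-\iota)$. Write $\mu F(y)=\sum_z\mu(z)F(y+z)$.

**Lemma 4.** *Let $Z\sim\mu_\pm$ be independent of the walk. For all $\omega,x,y,j$,*
$$P^\omega_x(X_j=y)\le\frac{C}{(j+1)^{(d-1)/2}},\qquad P^\omega_x(X_j+Z=y)\le\frac{C}{m(j+m)^{(d-1)/2}}.\tag{2}$$
*Let $\tau$ be a constant $t\ge2$ or $\tau_t$. In any environment, the expected number of visits to a given site before $\tau$ is at most $C\log t$. The averaged walk started from $\mu_\pm$ visits a given site before $\tau$ with probability at most $C(\log t)/m$.*

*Proof.* Take $x=0$. The first bound follows from Lemma 3(a), since $X_j=\Gamma(N_j,j-N_j)$. By (S1), for $Z\sim\mu_+$ we can realize $X_j+Z$ as $\Gamma(N_j+m-\iota,\,j-N_j+\iota)$. Given the stacks and arrows, the first index takes each value with probability at most $C/m$. Lemma 3(a) now gives the second bound, and $\mu_-$ is symmetric.

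For the last two claims, sum over $j$ and use $d\ge3$. By translation invariance, the averaged walk started from $Z$ has at time $j$ the law of $X_j+Z$. ∎

**Lemma 5 (restart).** *Let $t$ be large and $\log^2t\le m\le t$. The following hold in every environment.*

(a) *For $j\le t$, we have $\mu_-h_j-2m\le h_j\le\mu_+h_j+2m$.*

(b) *Let $\psi:\mathbb R\to[0,1]$ be nondecreasing and Lipschitz, and put $F(y)=E^\omega_y\psi(Y_{\tau_t})$. Then $\mu_-F-\epsilon\le F\le\mu_+F+\epsilon$, where $\epsilon=Cm\|\psi'\|_\infty+1/t$.*

*Proof.* It suffices to work at the origin. Each step has either type with conditional probability at least $\kappa$. So, outside an event of probability $2e^{-cm}$, the arrow path from $(0,0)$ lies at time $m$ between $(\iota,m-\iota)$ and $(m-\iota,\iota)$. It then stays between the arrow paths from these two points, whose images are walks started from $\mu_-$ and $\mu_+$. Since $N$ changes by at most $m$ in $m$ steps, (a) follows.

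For (b), apply Lemma 3(b) with $x=m$, all $n\le2t^2$ and all integers $|y|\le Ct^2$. Outside an event of probability $Ct^4e^{-cm}$, the relation $z\preceq z'$ on these antidiagonals implies $\ell\cdot\Gamma(z)\le\ell\cdot\Gamma(z')+m+1$. Hence for $j\le t^2$ the variable $Y_j$ lies, up to $Cm$, between its counterparts for the two restarted walks. Finally, $\mathbb P(\tau_t>t^2)\le Ce^{-t}$. ∎

## 3. A covariance inequality

The next lemma adapts the hybrid argument of O'Donnell, Saks, Schramm and Servedio [OSSS]. It holds for any i.i.d. law of $U$.

Start the walk from a finitely supported law $\mu$ and stop it at a time $\tau$, either constant or equal to $\tau_t$. Let $f$ be a bounded function of the stopped marked path, with natural filtration $(\mathcal F_j)$. Put $F(\omega)=E^\omega_\mu f$ and $M_j=E^\omega_\mu[f\mid\mathcal F_j]$. Let $T_x$ be the first time at $x$.

On $\{T_x<\tau\}$, let $b_x$ be the oscillation of $M_{T_x}$ as $U_x$ varies, with the path up to $T_x$ and all other coordinates fixed. For a function $G(\omega)$, let $\Delta_xG$ be its change when $U_x$ is resampled.

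**Lemma 6.** *For bounded $G$, there are random variables $D_x$ such that*
$$|\operatorname{Cov}(F,G)|\le\sum_x\mathbb E\big[1_{\{T_x<\tau\}}\,b_x\,|D_x|\big],$$
*and the conditional law of $D_x$ given $T_x<\tau$ is the law of $\Delta_xG$.*

*Proof.* Let $U'$ be an independent copy of $U$. Obtain $U^{[j]}$ from $U$ by substituting the values of $U'$ at $X_0,\dots,X_{j-1}$. Given the path up to time $j$, the coordinates of $U$ outside these sites still have their product law. So $U^{[j]}$ has the original product law given the path. In particular, $U^{[\tau]}$ is independent of $f$, and
$$\operatorname{Cov}(F,G)=\mathbb E\sum_{j<\tau}f\cdot\big(G(U^{[j]})-G(U^{[j+1]})\big).$$
Only the times $j=T_x$ contribute. Let $D_x$ be the corresponding difference. It has the stated conditional law.

Conditioning on $\mathcal F_j,U,U'$ replaces $f$ by $M_j$. On $\{T_x=j\}$, given $\mathcal F_j$ and all other coordinates, the pair $(U_x,U'_x)$ is exchangeable and $D_x$ is antisymmetric in it. We may therefore subtract from $M_j$ its value at $U_x=0$. The remainder is at most $b_x$ in absolute value. ∎

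## 4. Fluctuations are at most $n^{1/2+o(1)}$

For $s\in I=(-\frac12,\frac12)$, let $\mathbb P_s$ make the $U_x$ i.i.d. with density $1+s(2u-1)$. The original law is $\mathbb P_0$. By (S2), $a_j(s):=\mathbb E_sN_j$ is nondecreasing in $s$.

For an open interval $J\subset I$, write $\xi_n\prec n^\zeta$ *on $J$* if, for all $\varepsilon,D>0$,
$$\mathbb P_s(|\xi_n|>n^{\zeta+\varepsilon})\le n^{-D}$$
for large $n$, locally uniformly in $s\in J$. Such bounds survive union bounds over polynomially many sites. They therefore also hold with the starting point replaced by $X_i$, for any $i\le n^C$. For polynomially bounded variables they pass to moments and to quenched expectations.

Let $\mathcal P_0,\mathcal P_1,\mathcal P_\omega$ be the transition operators of $r_0,r_1,\omega$, and put $g_j=1+(\mathcal P_1-\mathcal P_0)h_j$. The identity $h_{j+1}=\alpha+\mathcal P_\omega h_j$ can be written as
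$$h_{j+1}=\mathcal P_0h_j+\alpha g_j=1+\mathcal P_1h_j-(1-\alpha)g_j.\tag{3}$$
For a second environment $\omega'$, it follows that $h'_{j+1}-h_{j+1}=\mathcal P_{\omega'}(h'_j-h_j)+(\alpha'-\alpha)g_j$. Thus
$$h'_j-h_j=\sum_{i<j}\mathcal P_{\omega'}^{\,i}\big[(\alpha'-\alpha)g_{j-1-i}\big].\tag{4}$$

We first prove a sharp-threshold estimate, in the spirit of [DRT].

**Lemma 7.** *Suppose that $\max_{j\le n}|h_j(0)-a_j(s)|\prec n^\zeta$ on $J$, where $\zeta>0$. Let $\gamma\in(\zeta/2,1)$ and $\delta=n^{\zeta-2\gamma}$. Then, on $J$,*
$$\max_{j\le n}\big(a_j(s-\delta)-h_j(0)\big)_+\prec n^\gamma,\qquad \max_{j\le n}\big(h_j(0)-a_j(s+\delta)\big)_+\prec n^\gamma.$$

*Proof.* We prove the first bound, the second being symmetric. Fix $s_0\in J$, $j\le n$ and $\varepsilon>0$. Put $m=\lceil n^\gamma\rceil$ and
$$F=\mu_-h_j(0),\qquad G=1\{F<a_j(s_0-\delta)-n^{\gamma+\varepsilon}\},\qquad Q(s)=\mathbb E_sG.$$
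For $s\in[s_0-\delta,s_0]$ we have $\mathbb E_sF\ge a_j(s_0-\delta)$, so $|\operatorname{Cov}_s(F,G)|\ge n^{\gamma+\varepsilon}Q(s)$.

Apply Lemma 6 with $f=N_j$. By (4), Lemma 4 and the hypothesis,
$$b_x\le C\log n\,\max_{i\le n}|g_i(x)|\prec n^\zeta.$$
Also $b_x\le n$, and only polynomially many sites can be reached. The last bound in Lemma 4 then gives, for any $D$ and large $n$,
$$n^{\gamma+\varepsilon}Q(s)\le n^{\zeta-\gamma+\varepsilon/2}\sum_x\mathbb E_s|\Delta_xG|+n^{-D}.$$

Given the other coordinates, $G$ is the indicator that $U_x$ lies below some threshold $u$. Its conditional mean has $s$-derivative $-u(1-u)$, and the conditional mean of $|\Delta_xG|$ is at most $Cu(1-u)$. Hence $\sum_x\mathbb E_s|\Delta_xG|\le-CQ'(s)$, and
$$-Q'(s)\ge c\,\delta^{-1}n^{\varepsilon/2}\big(Q(s)-n^{-D}\big).$$
Integration gives $Q(s_0)\le\exp(-cn^{\varepsilon/2})+n^{-D}$, locally uniformly in $s_0$. Lemma 5(a) and a union bound over $j$ finish the proof. ∎

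**Proposition 8.** *There is a continuous nondecreasing function $\theta$ on $I$ such that, with $v(s)=u_0+\theta(s)w$,*
$$\max_{j\le n}|N_j-j\theta(s)|\prec n^{1/2},\qquad\max_{j\le n}|X_j-jv(s)|\prec n^{1/2}\qquad\text{on }I.$$

*Proof.* Suppose that
$$\max_{j\le n}|N_j-a_j(s)|\prec n^\zeta\quad\text{on }I\tag{5}$$
for some $\zeta=\frac12+3\eta\in(\frac12,1]$. This is trivially true for $\zeta=1$. We improve the exponent.

Differentiating the density gives $a_j'(s)=\mathbb E_s[N_jS]$, where $S$ is the sum of the scores $(2U_x-1)/(1+s(2U_x-1))$ over the distinct sites among $X_0,\dots,X_{j-1}$. Unvisited sites contribute zero. Summed in order of discovery, $S$ is a martingale with at most $j$ bounded increments. As in [OS], Cauchy–Schwarz gives
$$|a_j'(s)|\le C\sqrt{j\operatorname{Var}_sN_j}\le n^{1/2+\zeta+o(1)}.$$
Lemma 7 with $\gamma=\zeta-\eta$, for which $\delta=n^{-1/2-\eta}$, now yields
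$$\max_{j\le n}|h_j(0)-a_j(s)|\prec n^{\zeta-\eta}.$$

Consider $k=\lceil n^\eta\rceil$ consecutive time blocks of length $n$, and write
$$N_{(i+1)n}-N_{in}-a_n=\big[N_{(i+1)n}-N_{in}-h_n(X_{in})\big]+\big[h_n(X_{in})-a_n\big].$$
The first brackets are martingale differences and are $\prec n^\zeta$. By Burkholder's inequality their partial sums are $\prec\sqrt k\,n^\zeta$. The partial sums of the second brackets are $\prec kn^{\zeta-\eta}$. An incomplete last block is controlled by (5).

So up to time $kn$, the process $N$ differs by $\prec n^{\zeta+\eta/2}$ from a deterministic sequence, and hence from its mean. This proves (5) with the exponent
$$\frac{\zeta+\eta/2}{1+\eta}=\frac12+\frac{3\eta}{1+\eta}.$$
The iterates tend to $1/2$, so (5) holds with $\zeta=1/2$.

Consequently $|a_{i+j}-a_i-a_j|=|\mathbb E_sh_j(X_i)-a_j|\le(i+j)^{1/2+o(1)}$. Thus $\lim_k a_{2^kn}/(2^kn)$ exists and is within $n^{-1/2+o(1)}$ of $a_n/n$. It does not depend on $n$, because $a_{2^kn}=na_{2^k}+o(2^k)$. Call it $\theta(s)$. The convergence is locally uniform, so $\theta$ is continuous and nondecreasing. The bound for $X$ follows from Azuma's inequality. ∎

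**Proof of Theorem 1 when $v=v(0)\ne0$.** Let $l$ be a unit vector near $v/|v|$, and let $b>0$. By Proposition 8, the probability of reaching $\{x\cdot l<-bL\}$ before $\{x\cdot l>L\}$ decays faster than every power of $L$. For uniformly elliptic i.i.d. environments in $d\ge2$, the following are known.

- Such decay, with any power larger than $15d+5$, implies Sznitman's condition $(T')$ [BDR].
- Under $(T')$, the regeneration times have all moments, and the averaged invariance principle holds with nondegenerate covariance [Sz].
- These conclusions imply the quenched invariance principle with the same covariance [BZ, RS].

This proves Theorem 1 when $v\ne0$.

If $w=0$, the local drift is constant. If it is nonzero, Azuma's inequality gives the same decay. If it is zero, the environment is balanced and Theorem 1 is Lawler's theorem [L].

## 5. Proof of Theorem 2

Here $\varphi$ is a step function with its jump at $1-p$, and $\mathbb P_s$ is the two-valued law with density $p+sp(1-p)$. By Proposition 8, it suffices to show that $\theta$ is not constant on any open interval $J\subset I$. Suppose that it is.

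**Step 1: the quenched mean is almost flat.** We claim that, for every $\zeta>0$,
$$\max_{j\le n}|h_j(0)-j\theta|\prec n^\zeta\quad\text{on }J.\tag{6}$$
This holds for $\zeta=1/2$. Assume it for some $\zeta\le1/2$, and apply Lemma 7 with $\gamma=2\zeta/3$. Summing over $k=n^3$ blocks of length $j\le n$ gives
$$a_j(s-\delta)-n^{\gamma+o(1)}\le a_{kj}(s)/k\le a_j(s+\delta)+n^{\gamma+o(1)}.$$
The middle term is $j\theta+o(1)$ by Proposition 8. These bounds are locally uniform on $J$ and $\theta$ is constant, so $|a_j(s)-j\theta|\le n^{\gamma+o(1)}$ locally uniformly. Lemma 7 now gives (6) with exponent $2\zeta/3$. Iteration proves the claim.

**Step 2: duality.** Apply $\mathcal P_1$ to the first expression for $h_{j+1}$ in (3), and $\mathcal P_0$ to the second. Since these operators commute,
$$g_{j+1}=\mathcal P_1(\alpha g_j)+\mathcal P_0((1-\alpha)g_j).$$
That is, $g_{j+1}(x)=\sum_e\omega_{x+e}(e)g_j(x+e)$, with $g_0=1$. On the other hand, $\pi_j(x):=\sum_yP^\omega_y(X_j=x)$ satisfies $\pi_{j+1}(x)=\sum_e\omega_{x-e}(e)\pi_j(x-e)$, with $\pi_0=1$. So $g_j(0)$ equals $\pi_j(0)$ evaluated in the environment $(\omega_{-x})_x$.

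Put $\beta=1-1/n$ and
$$g=\frac1n\sum_{j\ge0}\beta^jg_j(0),\qquad\pi=\frac1n\sum_{j\ge0}\beta^j\pi_j(0).$$
These variables are nonnegative, have mean one and have the same law. Since $g_j\le1+j$, we have $g\le Cn$, and the terms with $j>n^2$ are negligible. By (6), $g\prec n^\zeta$ for every $\zeta>0$. Hence, for $s\in J$,
$$\mathbb P_s(\pi\ge\tfrac12)=\mathbb P_s(g\ge\tfrac12)\ge n^{-o(1)}.\tag{7}$$

Moreover, changing $\alpha_0$ changes $\pi$, and therefore $g$, by a factor of at most $1/\kappa$. Indeed,
$$\pi=\frac1n\cdot\frac{\sum_yE^\omega_y\beta^{T_0}}{\sum_e\omega_0(e)\,(1-E^\omega_e\beta^{T_0})},$$
and the expectations here do not depend on $\alpha_0$.

**Step 3: overlap.** We use reverse hypercontractivity [MOS] in the following form. If $\Xi$ has independent coordinates and $\Xi'$ is obtained by resampling each one independently with probability $\varepsilon$, then
$$\mathbb P(\Xi\in A,\ \Xi'\in B)\ge\big(\mathbb P(\Xi\in A)\,\mathbb P(\Xi\in B)\big)^{2/\varepsilon}.\tag{8}$$
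This is proved there for finite product spaces, and extends to $[0,1]^{\mathbb Z^d}$ by approximation.

Fix $s<s'$ in $J$, and take $\Xi$ uniform on $[0,1]^{\mathbb Z^d}$. Using quantile maps, construct $\omega\sim\mathbb P_s$ from $\Xi$ and $\omega'\sim\mathbb P_{s'}$ from $\Xi'$. Then $\mathbb E(\alpha_0'-\alpha_0)_-\le\varepsilon$, while $\mathbb E(\alpha_0'-\alpha_0)$ is positive and does not depend on $\varepsilon$. Fix $\varepsilon>0$ so small that
$$\kappa^2\,\mathbb E(\alpha_0'-\alpha_0)_+>\kappa^{-2}\,\mathbb E(\alpha_0'-\alpha_0)_-.$$

Write $\pi'=\pi(\omega')$ and $g=g(\omega)$. Compare them with their values when $\alpha'_0=\alpha_0=\kappa$, which are independent of $(\alpha_0,\alpha'_0)$. Step 2, followed by (7) and (8), gives
$$\mathbb E[\pi'(\alpha'_0-\alpha_0)g]\ge c\,\mathbb E[\pi'g]\ge n^{-o(1)}.$$
But (4) and translation invariance give
$$\mathbb E[\pi'(\alpha'_0-\alpha_0)g]=\frac1{n^2}\sum_{j\ge1}\beta^{j-1}\big(a_j(s')-a_j(s)\big).$$
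Since $\theta(s')=\theta(s)$, this is at most $n^{-1/2+o(1)}$, a contradiction. ∎

## 6. Decoupling at zero velocity

From now on $s=0$ and $v=0$. In particular, $u_0$ and $u_1$ are multiples of $w$. Write $\tau=\tau_t$ and $F(y)=E^\omega_y\psi(Y_\tau)$.

**Lemma 9.** *If $\psi$ is real and $|\psi|\le1$, then $\operatorname{Var}(\mu_\pm F(0))\le C(\log t)^{5/2}m^{-1/2}$.*

*Proof.* Fix $\omega$ and a starting point $y$. Put $\beta=1-1/t$, $H(y,x)=P^\omega_y(T_x<\tau)$ and
$$\psi_y(x)=\psi(\ell\cdot(x-y)),\qquad\Phi(x)=E^\omega_x\psi_y(X_\tau),\qquad\hat\Phi=(1-\beta)\psi_y+\beta\Phi.$$
Then $\Phi=\mathcal P_\omega\hat\Phi$ and $F(y)=\Phi(y)$. Let $\nabla=(\mathcal P_1-\mathcal P_0)\hat\Phi$.

For $f=\psi(Y_\tau)$, the martingale $M_j$ equals $\Phi(X_j)$ before $\tau$. By ellipticity, its next increment has conditional variance at least $c\nabla(X_j)^2$. Its total variance is at most 1. Keeping only first visits, we obtain
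$$\sum_xH(y,x)\nabla(x)^2\le C.$$

If $\omega'$ differs from $\omega$ only at $x$, then
$$\Phi'-\Phi=\beta\mathcal P_{\omega'}(\Phi'-\Phi)+(\alpha'_x-\alpha_x)\nabla(x)1_{\{x\}}.$$
Lemma 4 gives $|\Phi'(x)-\Phi(x)|\le C\log t\,|\nabla(x)|$. Writing $b_x(y)$ for the oscillation $b_x$ when the walk starts at $y$, we conclude that
$$\sum_xH(y,x)\,b_x(y)^2\le C\log^2t\qquad\text{for all }\omega,y.\tag{9}$$

Let $\bar F=\mu_\pm F(0)$. We also have $\Phi'(y)-\Phi(y)=H(y,x)(\Phi'(x)-\Phi(x))$, so
$$|\Delta_x\bar F|\le\sum_y\mu_\pm(y)H(y,x)b_x(y).$$
Jensen's inequality and (9) give $\sum_x(\Delta_x\bar F)^2\le C\log^2t$. Now apply Lemma 6 with $G=\bar F$, followed by Cauchy–Schwarz. For the walk started from $\mu_\pm$,
$$\operatorname{Var}\bar F\le\Big(\sum_x\mathbb E[1_{\{T_x<\tau\}}b_x^2]\Big)^{1/2}\Big(\sum_x\mathbb P(T_x<\tau)\,\mathbb E(\Delta_x\bar F)^2\Big)^{1/2}.$$
The first sum is at most $C\log^2t$ by (9). The second is at most $C(\log t)^3/m$ by Lemma 4. ∎

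We next transfer this estimate to the position of the walk itself.

**Proposition 10.** *Let $t$ be large, $\log^2t\le m\le t$ and $R\ge m$. For every $j\ge0$ and every Lipschitz $\psi:\mathbb R\to\mathbb C$ of bounded variation,*
$$\mathbb E\Big[\big|F(X_j)-\mathbb E\psi(Y_\tau)\big|\,1_{\{|Y_j|\le R\}}\Big]\le Cm\|\psi'\|_\infty+(\log t)^C\,Rm^{-5/4}\,\|\psi'\|_1.$$

*Proof.* By decomposing $\psi$ into monotone parts and rescaling, we may assume that it increases from 0 to 1. Put $\Psi_\pm=|\mu_\pm F-\mathbb E\psi(Y_\tau)|$. Applying Lemma 5(b) twice in each direction gives
$$|F-\mathbb E\psi(Y_\tau)|\le\mu_+\Psi_++\mu_-\Psi_-+Cm\|\psi'\|_\infty+2/t.$$
It remains to bound $\mathbb E[\Psi_\pm(X_j+Z)1_{\{|Y_j|\le R\}}]$ for independent $Z\sim\mu_\pm$.

Let $\Pi$ be the orthogonal projection onto $w^\perp$. The vector $\Pi(X_j+Z)$ is a sum of $j+m$ bounded martingale increments. So, outside an event of probability $Ce^{-c\log^2t}$, the condition $|Y_j|\le R$ forces $X_j+Z$ to lie in
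$$\mathcal D=\{x\in\mathbb Z^d:\ |\ell\cdot x|\le CR,\ |\Pi x|\le\sqrt{j+m}\,\log t\}.$$
This set has at most $CR(\sqrt{j+m}\log t)^{d-1}$ points. The second bound in (2) holds in every environment, so the contribution of $\mathcal D$ is at most
$$\frac{C}{m(j+m)^{(d-1)/2}}\sum_{x\in\mathcal D}\mathbb E\Psi_\pm(x)\le(\log t)^CRm^{-5/4},$$
by Lemma 9. The remaining errors are absorbed because $Rm^{-5/4}\ge t^{-1/4}$. ∎

## 7. The invariance principle at zero velocity

For $k=1,2$, apply Proposition 10 to $\psi(y)=y^k$, with the argument clipped at $\pm t^{1/2+\varepsilon}$. Take $m=\lceil t^{0.45}\rceil$ and $R=t^{0.51+\varepsilon}$. For $j\le t^{1.02}$, Proposition 8 removes the clipping and the indicator at negligible cost. Since $0.51-\frac54\cdot0.45<-0.05$ and $\varepsilon$ is arbitrary,
$$\mathbb E\big|E^\omega_{X_j}[Y_\tau^k]-\mathsf M_k(t)\big|\le t^{k/2-0.05+o(1)},\qquad\mathsf M_k(t):=\mathbb E\,Y_{\tau_t}^k.\tag{10}$$

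For $t'\ge t$, a geometric time of mean $t'$ is a sum of geometrically many independent copies of $\tau_t$. Hence
$$\operatorname{Law}(\tau_{t'})=\frac t{t'}\operatorname{Law}(\tau_t)+\Big(1-\frac t{t'}\Big)\operatorname{Law}(\tau_{t'}+\tau_t),\tag{11}$$
with independent summands.

Take $t'=2t$. The quenched Markov property, (10) and (11) give $\mathsf M_1(2t)=2\mathsf M_1(t)+O(t^{0.45+o(1)})$. Since $\mathsf M_1(t)/t\to0$, summing over dyadic scales gives $|\mathsf M_1(t)|\le t^{0.45+o(1)}$.

Next expand $Y^2_{\tau_{t'}+\tau_t}$ at time $\tau_{t'}$, for $t\le t'\le2t$. The cross term has expectation $O(t^{0.95+o(1)})$, by (10), the bound on $\mathsf M_1$ and Proposition 8. So (10) and (11) give
$$\mathsf M_2(t')/t'-\mathsf M_2(t)/t=O(t^{-0.05+o(1)}).$$
Thus $\mathsf M_2(t)=\sigma_\ell^2t+O(t^{0.95+o(1)})$ for some $\sigma_\ell\ge0$.

Finitely many vectors $\ell$ with $\ell\cdot w=1$ determine any linear or quadratic form on $\mathbb R^d$. So there is a positive semidefinite matrix $\Sigma$, with $\ell^{\mathsf T}\Sigma\ell=\sigma_\ell^2$, such that for $j\le t^{1.02}$,
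$$\mathbb E\big|E^\omega_{X_j}[X_\tau-X_0]\big|\le Ct^{0.46},\qquad\mathbb E\big|E^\omega_{X_j}[(X_\tau-X_0)^{\otimes2}]-t\Sigma\big|\le Ct^{0.96}.\tag{12}$$

Given $n$, put $t=n^{0.99}$. Cut time into $k=\lceil2n/t\rceil$ blocks whose lengths are independent copies of $\tau_t$. With probability tending to one faster than any power of $n$, the $i$th block ends at time $it+o(n)$, uniformly in $i$, and before $t^{1.02}$.

Divide the increments of $X$ over the blocks by $\sqrt n$. Take their conditional moments given $\omega$ and the past. By (12) and Proposition 8, each of the following has averaged expectation $O(n^{-c})$:

- the sum of the norms of the conditional means, since $kt^{0.46}n^{-1/2}=O(n^{-c})$;
- the sum of the distances of the conditional second moments from $(t/n)\Sigma$;
- the sum of the fourth powers of the maximal rescaled displacements within the blocks.

These expectations are summable along $n=2^i$. So, for almost every $\omega$, the corresponding quenched expectations tend to zero along this sequence. The functional central limit theorem for martingale difference arrays gives quenched convergence on $[0,1]$, along $n=2^i$, to Brownian motion with covariance $\Sigma$. For general $n$ and a time horizon $T$, choose $2^i\in[nT,2nT)$ and use Brownian scaling.

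It remains to prove that $\Sigma$ is positive definite.

## 8. Nondegeneracy

In a direction orthogonal to $w$, the walk is a martingale whose conditional variances are bounded below. So it suffices to prove $\sigma_\ell>0$ when $\ell\cdot w=1$. We first show that the fluctuations exceed every power of the logarithm. Proposition 10 then amplifies them.

Put $\varepsilon_0=10^{-4}$ and $W(t)=\max\{x\ge0:\mathbb P(|Y_{\tau_t}|\ge x)\ge\varepsilon_0\}$.

**Lemma 11.** *For every $\Lambda$, we have $W(n)\ge(\log n)^\Lambda$ for all large integers $n$.*

*Proof.* It suffices to prove the following claim. For each $\rho>0$ there is $c_\rho>0$ such that, for large $n$,
$$1\le j\le n^{1/10},\quad\mathbb P(|Y_j|\ge x)\ge\rho\quad\Longrightarrow\quad W(n)\ge c_\rho\,x\log n-C.\tag{13}$$
Indeed, $j=1$ gives $W(n)\ge c\log n$. Also, for $x=W(\lfloor n^{1/20}\rfloor)$, some $j\le n^{1/10}$ satisfies the hypothesis with $\rho=\varepsilon_0/2$. Iteration then proves the lemma.

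By exchanging the types and replacing $\ell$ by $-\ell$ if necessary, assume $\mathbb P(Y_j\ge x)\ge\rho/2$. Let $k$ be the largest integer with $(\rho^2/8)^k\ge n^{-1/20}$. Put $L=kj$ and $W=W(n)$.

*Pieces.* We use independent copies of $(U,V)$, all with the same stacks. The arrows of the original $(U,V)$ are called *true*. A *piece* is a stretch, of prescribed length, of an arrow path of a copy. By (S1), consecutive pieces from different copies are independent averaged marked walks.

The *gain* of a piece from $z$ to $z'$ is $\ell\cdot(\Gamma(z')-\Gamma(z))$. The piece is *matched* if the true path from $z$ reaches a point $\succeq z'$.

Let $\mathcal G$ be generated by the stacks and the copies. Given $\mathcal G$, being matched is an increasing event in $(U,-V)$. It is determined by the true arrows in the rectangle spanned by $z$ and $z'$. By translation invariance, its conditional probability $Q$ is therefore a function of the marked steps of the piece alone.

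For a piece started at the origin, its endpoint and the true endpoint are i.i.d. given the stacks. Hence $\mathbb P(Q\le q)\le q$ for $q\in[0,1]$. It follows that, for every event $A$,
$$\mathbb E[Q1_A]\ge\mathbb P(A)^2/2.\tag{14}$$

*Trials.* Call $u\in\{1,\dots,n\}$ regular if $\mathbb P(|Y_u|>W)\le1/10$. Since $\mathbb P(\tau_n=u)\ge1/(en)$, at most $n/100$ values are not regular. Fix an integer $n'\in[n/2,n]$. Choose a set $\mathcal U\subset[1,n/4]$ of at least $\sqrt n/10$ integers, at mutual distances at least $\sqrt n$, such that $u$ and $n'-L-u$ are regular for each $u\in\mathcal U$.

One copy supplies a base path $(z_u)$ from the origin. Trial $u\in\mathcal U$ consists of the base path up to time $u$, then $k$ middle pieces of length $j$, then a last piece of length $n'-L-u$. Every middle or last piece uses a new copy.

Let $A_u$ be the event that all middle pieces are matched and have gain at least $x$. Let $B_u\subset A_u$ require also that the first and last pieces are matched and have gain at least $-W$.

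The variable $p_u=\mathbb P(A_u\mid\mathcal G)$ is a function of the marked steps of the middle pieces. Its mean $\varrho$ does not depend on $u$. Harris's inequality given $\mathcal G$, the independence of the pieces and (14) give
$$\varrho\ge(\rho^2/8)^k\ge n^{-1/20},\qquad\mathbb P(B_u)\ge(2/5)^2\varrho.$$

*Second moment.* For $u<u'$ in $\mathcal U$, let $S$ be the event that both coordinates of $z_{u'}-z_u$ exceed $L$ and that $|\Gamma(z_{u'})-\Gamma(z_u)|_1>2L$. Each type has probability at least $\kappa$ at each step, so (2) gives
$$\mathbb P(S^c)\le Ce^{-c\sqrt n}+CL^dn^{-(d-1)/4}=o(n^{-1/10}).$$
On $S$, the events $A_u$ and $A_{u'}$ use disjoint coordinates of $(U,V)$, so they are independent given $\mathcal G$. Also on $S$, the middle pieces of trial $u$ use only stack entries consumed by the base path before time $u'$. By (S1), $p_{u'}$ is therefore independent of $1_Sp_u$. Thus
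$$\mathbb P(B_u\cap B_{u'})\le\mathbb E[1_Sp_up_{u'}]+\mathbb P(S^c)\le(1+o(1))\varrho^2.$$
Since $|\mathcal U|\varrho\to\infty$, the second moment method gives $\mathbb P(\bigcup_uB_u)\ge(2/5)^4-o(1)\ge1/40$.

*Conclusion.* On $B_u$, (S2) shows that the true path from the origin is at time $n'$ at a point $\succeq z$, where $\ell\cdot\Gamma(z)\ge kx-2W$. Choose $C_0$ so that the bound in Lemma 3(b) at $x=C_0$ is at most $1/200$.

If $kx-2W>W+C_0$, then $\mathbb P(Y_{n'}>W)\ge1/50$ for every $n'\in[n/2,n]$. This gives $\mathbb P(|Y_{\tau_n}|>W)\ge1/(100e)>\varepsilon_0$, contrary to the definition of $W$. Hence $3W\ge kx-C_0$, which proves (13). ∎

**End of the proof of Theorem 1.** Suppose that $\sigma_\ell=0$. Put $\gamma=0.48$ and $\nu=1/20$. By Section 7, $\mathbb EY_{\tau_t}^2\le Ct^{2\gamma}$. Take $\Lambda$ and $K$ large, and then a large integer $t_0$. Constants written $C$ below do not depend on these choices.

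By Markov's inequality,
$$\mathcal S=\sup_{t\ge t_0,\ x>0}\mathbb P(|Y_{\tau_t}|\ge x)\,(xt^{-\gamma})^\nu$$
is finite. Choose $(t,x)$ at which the expression is at least $\mathcal S/2$. Write $\tau=\tau_t$ and $\varepsilon=\mathbb P(|Y_\tau|\ge x)$.

Apply Lemma 11 at $t_0$, and use that $t^\gamma/(\log t)^\Lambda$ is increasing for $t\ge t_0$. This gives $\varepsilon x^\nu\ge\frac12\varepsilon_0(\log t)^{\nu\Lambda}$. Together with $\varepsilon x^2\le Ct^{2\gamma}$, it implies
$$(\log t)^{\Lambda/2}\le x\le t,\qquad\varepsilon\ge x^{-\nu}.\tag{15}$$

Put $k=K/\varepsilon$, and let $\tau'=\tau_{kt}$ be independent of $\tau$. By the choice of $(t,x)$, both $\mathbb P(|Y_\tau|\ge y)$ and $\mathbb P(|Y_{\tau'}|\ge y)$ are at most $2\varepsilon(k^\gamma x/y)^\nu$ for all $y>0$. With $x'=20^{1/\nu}K^\gamma x$ and $R=K^{1/\nu}k^\gamma x$, we obtain
$$\mathbb P(|Y_{\tau'}|\ge x')\le\tfrac1{10},\qquad\mathbb P(|Y_\tau|\ge R)\le\tfrac2k,\qquad\mathbb P(|Y_{\tau'}|\ge R)\le\tfrac2k.\tag{16}$$
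By (11), the laws of $\tau'$ and $\tau'+\tau$ are within $1/k$ in total variation. In particular, $\mathbb P(|Y_{\tau'+\tau}-Y_{\tau'}|\ge2R)\le5/k$.

For $|\lambda|\le1/(10x')$, let $\psi(y)=e^{i\lambda y}$, with the argument clipped at $\pm2R$. Then $\|\psi'\|_\infty\le1/x$ and $\|\psi'\|_1\le4R/x$. Apply Proposition 10 at the independent time $j=\tau'$, with $m=\lceil x/k\rceil$. Its hypotheses hold by (15). Since $k\le Kx^{1/20}$, its error is at most
$$\frac Ck+C_K(\log t)^Ck^3x^{-1/4}\le\frac1k\Big(C+C_K(\log t)^Cx^{-1/20}\Big)\le\frac{C+1}k.$$
The last inequality holds by (15), for $\Lambda$ and then $t_0$ large.

Let $\chi$ and $\tilde\chi$ be the characteristic functions of $Y_\tau$ and $Y_{\tau'}$. The preceding estimates and the quenched Markov property at $\tau'$ give
$$\tilde\chi(\lambda)=\mathbb Ee^{i\lambda Y_{\tau'+\tau}}+O(1/k)=\tilde\chi(\lambda)\chi(\lambda)+O(1/k),$$
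with constants independent of $K$. The first bound in (16) gives $|\tilde\chi(\lambda)|\ge1/2$. Hence $1-\operatorname{Re}\chi(\lambda)\le C/k$.

Average this over $|\lambda|\le1/(10x')$, using $1-(\sin u)/u\ge c\min\{1,u^2\}$. We get
$$\varepsilon\,(x/x')^2\le C/k=C\varepsilon/K,$$
that is, $K^{1-2\gamma}\le C$. This is false for large $K$. Therefore $\sigma_\ell>0$, and Theorem 1 is proved. ∎
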